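\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\K}{\mathcal K}
\newcommand{\HH}{\mathcal H}
\newcommand{\QQ}{\mathcal Q}
\newcommand{\tP}{\widetilde P}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\size}{size}

\title{Bilinear Hilbert transforms with real-analytic variable coefficients.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the local bilinear singular integral $\int f(\gamma_1(x,t))\,g(\gamma_2(x,t))\,K(x,t)\,dt$ on the line is bounded in the local $L^2$ range for all real-analytic maps with $\gamma_i(x,0)=x$. No curvature, nondegeneracy or translation invariance is assumed. In the nondegenerate case we reach the whole range of Lacey and Thiele. As an application, we get local estimates for bilinear pseudodifferential operators whose singular line turns with the point $x$.
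\end{abstract}

\tableofcontents

\section{Introduction}

The model for singular bilinear operators on the line is the bilinear Hilbert transform
$$H_{\lambda_1,\lambda_2}(f,g)(x):=\mathrm{p.v.}\int_\R f(x-\lambda_1t)\,g(x-\lambda_2t)\,\frac{dt}{t}.$$
Its symbol jumps across the line $\Delta=\{\lambda_1\alpha+\lambda_2\beta=0\}$ of the frequency plane. When $0,\lambda_1,\lambda_2$ are distinct, M.~Lacey and C.~Thiele \cite{LT} proved that it maps $L^p\times L^q$ into $L^r$ for
\begin{equation}\label{LTrange}
\frac1r=\frac1p+\frac1q,\qquad 1<p,q\le\infty,\qquad \frac23<r<\infty .
\end{equation}
How strongly may such an operator depend on the point $x$ and remain bounded? Three kinds of deformation have been studied.

\medskip
The first keeps $\Delta$ fixed and lets the kernel or the symbol depend on $x$. This is the setting of the $T(1)$ theorem of \cite{T1} and of the local estimates of F.~Bernicot \cite{B}, which are our starting point. These classes are tied to the affine structure of $\R$, and a nonlinear change of variable does not preserve them.

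The second keeps translation invariance and lets $\Delta$ approach a degenerate direction. L.~Grafakos and X.~Li \cite{GL} obtained bounds independent of $\Delta$ in the local $L^2$ range
\begin{equation}\label{L2range}
\frac1r=\frac1p+\frac1q,\qquad 2<p,q<\infty,\qquad 1<r<2 .
\end{equation}
See \cite{Th} for the first uniform estimate and \cite{UW} for larger ranges.

The third replaces $\lambda_2t$ by a curve. Curves without a linear term were treated by X.~Li \cite{Li}, V.~Lie \cite{Lie1}, and X.~Li and L.~Xiao \cite{LX}. For the hybrid curves $at+bt^\alpha$, modulation invariance and curvature are both present. They were treated by A.~Gaitan and V.~Lie \cite{GaL} for $\alpha\ne2$, and very recently by Lie \cite{Lie2} for $\alpha=2$. Monomial curves with a coefficient depending on $x$ are studied in \cite{GP}.

\medskip
In the linear theory, all such local deformations fall under one theorem. By the work of M.~Christ, A.~Nagel, E.M.~Stein and S.~Wainger \cite{CNSW}, completed by Stein and B.~Street \cite{SS}, the operator $\int f(\gamma(x,t))K(t)\,dt$ is locally bounded on $L^p$ for every real-analytic $\gamma$ with $\gamma(x,0)=x$. Our main result is the bilinear counterpart on the line.

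Let $J$ be a compact interval. Let $\gamma_1,\gamma_2$ be real-analytic functions near $J\times\{0\}$ with $\gamma_i(x,0)=x$. By a \emph{kernel} we mean a distribution $K(x,\cdot)$ depending smoothly on $x$ such that, for all $m,n\ge0$,
\begin{equation}\label{kernel}
|\partial_x^m\partial_t^nK(x,t)|\lesssim|t|^{-1-n}\quad(t\ne0),\qquad |\partial_x^m\widehat K(x,\xi)|\lesssim1 .
\end{equation}
The Fourier transform is taken in $t$. We set
$$T(f,g)(x):=\int f(\gamma_1(x,t))\,g(\gamma_2(x,t))\,K(x,t)\,dt .$$

\begin{thm}\label{main}
There is $a>0$ such that, for every kernel $K$ supported in $J\times[-a,a]$ and all exponents satisfying \eqref{L2range}, the operator $T$ is bounded from $L^p(\R)\times L^q(\R)$ into $L^r(\R)$. The bound depends on $K$ only through the constants in \eqref{kernel}.
\end{thm}

For instance, take $\gamma_1=x-t$ and $\gamma_2=x-xt$. Blowing up at $x=\lambda$ gives back the uniform bounds of \cite{GL} for $H_{1,\lambda}$. With $\gamma_2=x-xt+t^2$, a degenerating line and a parabola are both present in every neighbourhood of the origin. If no degeneration occurs, we get all the exponents of \cite{LT,B,Lie2}.

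\begin{thm}\label{trans}
Assume in addition that $0$, $\partial_t\gamma_1(x,0)$ and $\partial_t\gamma_2(x,0)$ are distinct for each $x\in J$. Then the conclusion of Theorem \ref{main} holds in the range \eqref{LTrange}.
\end{thm}

We deduce local estimates of the kind proved in \cite{B}, for a line $\Delta$ which moves with $x$ and may cross the degenerate directions. We write
$$T_\sigma(f,g)(x)=\iint e^{ix(\alpha+\beta)}\sigma(x,\alpha,\beta)\widehat f(\alpha)\widehat g(\beta)\,d\alpha\,d\beta .$$

\begin{cor}\label{pdo}
Let $\lambda_1,\lambda_2:\R\to\R$ be real-analytic, let $\tau\in S^0_{1,0}$, and let $\sigma(x,\alpha,\beta)=\tau(x,\lambda_1(x)\alpha+\lambda_2(x)\beta)$. In the range \eqref{L2range}, for every bounded interval $I$ and every $\delta>0$,
$$\|T_\sigma(f,g)\|_{L^r(I)}\lesssim_{I,\delta}\sum_{k\ge1}2^{-k\delta}\|f\|_{L^p(2^kI)}\|g\|_{L^q(2^kI)} .$$
If $\lambda_1,\lambda_2$ have a common period, then $T_\sigma$ maps $L^p(\R)\times L^q(\R)$ into $L^r(\R)$.
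\end{cor}

Let us describe the proof. The level curves of $x,\gamma_1,\gamma_2$ form a three-web in the $(x,t)$ plane. We cut the plane into sectors, and in each of them we straighten the web by one change of variables, up to an error which at every scale has exactly the size dictated by the curvature of the web. Low frequencies do not see this error. At all higher frequencies the curvature gives decay. What remains is a flat web whose kernel is singular along a \emph{curve}. We lift it to three dimensions and use the following result, in which $\jb z=(1+z^2)^{1/2}$.

\begin{thm}\label{tri}
Let $\varrho:\R^3\to\R$ be smooth, with bounded derivatives of orders $1,2,3$ and with $|\partial_i\varrho|\gtrsim1$ for $i=0,1,2$. Suppose that $\kappa_k(x,\cdot)$ and $\nabla_x\kappa_k(x,\cdot)$ are bounded in $\mathcal S(\R)$, uniformly in $x$ and $k$, and that $\int\kappa_k(x,z)\,dz=0$. If $2<p_i<\infty$ and $\sum1/p_i=1$, then
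$$\sum_{k\ge0}\Big|\int_{\R^3}F_0(x_1,x_2)F_1(x_2,x_0)F_2(x_0,x_1)\,2^k\kappa_k\big(x,2^k\varrho(x)\big)\,dx\Big|\lesssim\prod_{i=0}^2\|F_i\|_{p_i}.$$
\end{thm}

\begin{rem}
Three ideas come from earlier work.
\begin{itemize}
\item The triangular Hilbert transform, which corresponds to $\varrho=x_0+x_1+x_2$, was recently bounded for $p_i=3$ in \cite{OAI}. We use the matrix energies and the trace inequality of that paper. What we add is a localized energy identity, which allows a curved surface and other exponents.
\item For one fixed curved web, decay at high frequencies is due to Christ \cite{C}. Our Proposition \ref{smooth} follows his scheme of local Fourier analysis and sublevel sets. We need it uniformly, with the correct frequency threshold, as the web becomes flat or degenerate.
\item Lie \cite{Lie2} uses an exponential chart to straighten the curve $at+bt^2$. Subsection \ref{straight} constructs such charts in general.
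\end{itemize}
\end{rem}

In Section \ref{reduction} we reduce Theorem \ref{main} to almost flat models, which are estimated in Section \ref{models}. Theorem \ref{tri} is proved in Section \ref{triangle} and Theorem \ref{trans} in Section \ref{more}. Section \ref{last} contains the proof of Corollary \ref{pdo} and shows that analyticity cannot be replaced by smoothness.

\section{Reduction of Theorem \ref{main} to almost flat models.}\label{reduction}

We set $\gamma_0(x,t)=x$ and $(p_0,p_1,p_2)=(r',p,q)$, so that $2<p_i<\infty$ and $\sum1/p_i=1$. A trilinear form is called \emph{bounded} if it is $O(\prod\|f_i\|_{p_i})$. We write $M$ for the Hardy--Littlewood operator and $M_2f=(M|f|^2)^{1/2}$.

Choose $a$ so that $\partial_x\gamma_i\approx1$ for $|t|\le a$. By H\"older's inequality in $x$, any $K$ with $\int\sup_x|K(x,t)|\,dt<\infty$ gives a bounded form.

Let $\psi\in C_c^\infty(-1,1)$ equal $1$ on $[-\frac12,\frac12]$, and let $\varphi\in C_c^\infty(\frac12,1)$ have integral $1$. For large $k$ put
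$$K^k(x,t)=K(x,t)\psi(2^kt)-\langle K(x,\cdot),\psi(2^k\cdot)\rangle\,2^k\varphi(2^kt).$$
Then $K-K^k$ is smooth, $K^k\to0$ as a distribution, and $K^k-K^{k+1}=2^k\kappa_k(x,2^kt)$, where
\begin{equation}\label{kappa}
(\kappa_k)\text{ is bounded in }C_c^\infty(\R^2),\quad \supp\kappa_k\subset\{\tfrac14\le|t|\le1\},\quad \int\kappa_k(x,t)\,dt=0 .
\end{equation}
So it suffices to bound, uniformly, finite sums over consecutive $k$ of
$$\Lambda_k(f_0,f_1,f_2):=\iint\prod_{i=0}^2f_i(\gamma_i(x,t))\,2^k\kappa_k(x,2^kt)\,dt\,dx .$$
By compactness and translation, we may assume that the supports lie in as small a neighbourhood of $(0,0)$ as we please.

\subsection{Monomial models.}

Suppose that no two of the $\gamma_i$ coincide identically. Then $d\gamma_i\wedge d\gamma_j\not\equiv0$ for $i\neq j$, because the level curves of $\gamma_i$ meet the line $t=0$, on which $\gamma_i=\gamma_j$. Write $(u,v,w)=(\gamma_0,\gamma_1,\gamma_2)$ and use $(u,v)$ as local coordinates. The \emph{curvature} of the web is
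$$\K:=\partial_u\partial_v\log(w_v/w_u).$$
It is a meromorphic function of $(x,t)$.

The objects below depend on a large parameter $N$ and on other parameters, among them an integer $k_1\ge0$. Put
$$D_R=\{(x,t)\in\C^2:\ |x|<R,\ \ 2^{-k_1}/R<|t|<R\}.$$
We write $o(1)$ for a function which, for each fixed $R$, is holomorphic on $D_R$ when $N$ is large and tends to $0$ there as $N\to\infty$, uniformly in the point and in all other parameters. By Cauchy's estimates, $\partial_x$ and $t\partial_t$ preserve this class. At the end $N$ is fixed, large enough.

\begin{df}
A \emph{monomial model} is a form $\sum_{k=0}^{k_1}\Lambda_k$ satisfying \eqref{kappa}, whose maps are real at real points, with $\gamma_0=x$, $\gamma_1=x+t^b(1+o(1))$ and one of the following:
\begin{itemize}
\item[(I)] $\gamma_2=x+\nu t^m(1+o(1))$, with $m\ge1$, $m\ne b$ and $\nu t^{m-b}=o(1)$;
\item[(II)] $\gamma_2=x+\mu t^b(1+o(1))$, with $0<|\mu|\lesssim1$, $|1-\mu|\approx1$ and $\K=ct^n(1+o(1))$.
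\end{itemize}
The integers $b\ge1$, $m$, $n$ are fixed. The reals $\nu,\mu,c$ are parameters, and $\nu$ or $c$ may vanish.
\end{df}

\begin{thm}\label{model}
For $N$ large, the monomial models are uniformly bounded.
\end{thm}

\begin{proof}[Proof of Theorem \ref{main}, assuming Theorem \ref{model}]
We use the maximal theorem of \cite{SS}: for real-analytic $\gamma_i$ with $\gamma_i(x,0)=x$ and small $a$, the operator
$$\mathcal M_if(x)=\sup_{0<s<a}\frac1s\int_{-s}^s|f(\gamma_i(x,t))|\,dt$$
maps $L^p(\R)$ into $L^p$ of a neighbourhood of $0$, for every $p>1$.

\medskip\noindent\textbf{First step: sectors.}
Consider the function $x$, the differences $\gamma_i-\gamma_j$, and the curvatures (when defined) for all labellings of the three maps. Omit those which vanish identically. Each is a quotient of analytic germs, and a nonzero analytic germ is a finite sum of distinct monomials multiplied by units. The modulus of the quotient of two distinct monomials either tends to $0$ or $\infty$ at the origin, or is a power of $|t|/|x|^\vartheta$ for some $\vartheta>0$.

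Hence there is a finite set $\Theta\subset(0,\infty)$ with the following property. Given $N$, remove from a small bidisc the axes and the zones
$$C_N^{-1}|x|^\vartheta\le|t|\le C_N|x|^\vartheta,\qquad\vartheta\in\Theta,$$
with $C_N$ large. On each of the remaining sectors, each of our functions equals $c\,x^{\alpha}t^{\beta}(1+O(1/N))$, with $c,\alpha,\beta$ independent of $N$. If two of these monomials have different exponents, one is $O(1/N)$ times the other throughout the sector. For the differences $\gamma_i-\gamma_j$ we have $\alpha\ge0$ and $\beta\ge1$. We take the supports of the $\Lambda_k$ in a bidisc $N$ times smaller.

Cut each $\Lambda_k$ by a smooth dyadic partition of unity into pieces where $x/\rho\in[\frac12,2]$, with $\rho=\pm2^{-j}$. Call $(\rho,k)$ \emph{exceptional} if $2^{-k}$ is within a factor $NC_N$ of some $|\rho|^\vartheta$. There are $O_N(1)$ such $k$ for each $\rho$. So these pieces contribute at most a multiple of
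$$\int|f_0|\,(\mathcal M_1|f_1|^2)^{1/2}(\mathcal M_2|f_2|^2)^{1/2},$$
which is bounded. The other pieces lie deep inside the sectors. We fix one sector.

\medskip\noindent\textbf{Second step: large displacements.}
Suppose that the monomial of $\gamma_1-x$ dominates $x$; the case of $\gamma_2$ is the same. It must then be $ct^\beta$. On each half of $\{|t|\approx2^{-k}\}$, the map $t\mapsto\gamma_1$ has size $\approx2^{-k\beta}\ge|x|$ and derivative $\approx2^{k-k\beta}$. By the Cauchy--Schwarz inequality in $t$, the sector contributes at most a multiple of
$$\int|f_0(x)|\Big(\int_{|x|}^\infty M_2f_1(y)\frac{dy}y\Big)(\mathcal M_2|f_2|^2)^{1/2}(x)\,dx .$$
This is bounded, by Hardy's inequality.

\medskip\noindent\textbf{Third step: small displacements.}
Otherwise all the differences are $O(|x|/N)$. If they all vanish, then $\Lambda_k=0$. If not, relabel the three maps so that $\gamma_2-\gamma_0$ has the smallest monomial, possibly zero. The three differences add up to zero. So either this monomial is $O(1/N)$ times that of $\gamma_1-\gamma_0$, or their quotient is a constant in $[-1,\frac12]$.

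For fixed $\rho$, the scales in the sector form an interval $k'\le k\le k'+k_1$. For $x_*\approx\rho$, let $\delta$ be the value of the monomial of $\gamma_1-\gamma_0$ at $(x_*,2^{-k'})$. Its size depends only on $\rho$, and $|\delta|\lesssim|\rho|/N$. Cut smoothly in $x$ into intervals of length $\approx|\delta|$, with centres $x_*$. Each piece involves the $f_i$ only within distance $O(|\delta|)$ of $x_*$. These neighbourhoods have bounded overlap as $x_*$ and $\rho$ vary. By H\"older's inequality for sums, it suffices to bound the pieces uniformly.

Substitute $x_*+\delta x$ for $x$ and $2^{-k'}t$ for $t$, and rescale the $f_i$ accordingly. Then
$$\gamma_1-\gamma_0=t^b(1+o(1)),\qquad\gamma_0=x+t^b(c'+o(1)),\quad c'=O(1),$$
the second because one of the three maps is $x$. Take $\gamma_0$ as the new variable $x$. The amplitude becomes $2^k(\kappa_k(x,2^kt)+O(2^{-k}))$, $0\le k\le k_1$, and the errors are summable. What remains is a monomial model. It is of type (II) if the monomials of $\gamma_2-\gamma_0$ and $\gamma_1-\gamma_0$ contain the same power of $t$, and of type (I) otherwise.
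\end{proof}

\subsection{Straightening the web.}\label{straight}

Each complex level curve of $u$, $v$ or $w$ is an annulus parametrized by $t$. We integrate the curvature once along each of the three families. The constants of integration are means over circles, so they are the same at all scales.

\begin{lem}\label{circle}
Let $G(y,t)$ be holomorphic, with $t\partial_tG=ct^n(1+o(1))$. Let $g(y)$ be its mean over $|t|=1$. If $c=0$, then $G=g(y)$. Otherwise $n\ne0$ and $G=g(y)+\frac cnt^n(1+o(1))$.
\end{lem}

\begin{proof}
The mean of $t\partial_tG$ over a circle vanishes, so $c\ne0$ forces $n\ne0$. On every circle $|t|=\text{const}$, the function $G-\frac cnt^n$ has mean $g(y)$, and its angular derivative is $ct^no(1)$.
\end{proof}

\begin{prop}\label{chart}
In case (II) there are holomorphic functions of one variable, real on the real axis,
$$U(u)=(1-\mu)u+o(1),\qquad V(v)=v+o(1),\qquad W(w)=w+o(1),$$
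such that
$$W=U+\mu V+\mu\nu t^m(1+o(1)),\qquad m=n+3b,\quad|\nu|\approx|c| .$$
If $c\neq0$, then $m\notin\{0,b\}$ and $\nu t^{m-b}=o(1)$.
\end{prop}

\begin{proof}
Each of $(u,t)$, $(v,t)$, $(w,t)$ is a coordinate system, and $o(1)$ has the same meaning in all three. We have $t\partial_t=bt^b(1+o(1))\partial_v$ at fixed $u$, and $t\partial_t=-bt^b(1+o(1))\partial_u$ at fixed $v$. It follows that $w_v=\mu(1+o(1))$ and $w_u=(1-\mu)(1+o(1))$. Hence
$$L:=\log\frac{(1-\mu)w_v}{\mu w_u}=o(1),\qquad L_{uv}=ct^n(1+o(1)).$$

Apply Lemma \ref{circle} to $L_v$ at fixed $v$. This gives $L_v=B'(v)+c_1t^{n+b}(1+o(1))$, with $B(0)=0$. Here $B=o(1)$, because $L_v$ is small on $|t|=1$. Next apply the lemma to $L-B(v)$ at fixed $u$:
$$L=B(v)-A(u)+c_2t^{n+2b}(1+o(1)),\qquad A=o(1),\quad|c_2|\approx|c| .$$
The last term is $o(1)$ since all the others are, and $n+2b\ne0$ if $c\ne0$.

Put $U=(1-\mu)\int_0^ue^A$ and $V=\int_0^ve^B$. At fixed $w$ we have $(1-\mu)\,du=-\mu e^L\,dv$, so
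$$d(U+\mu V)=\mu e^B(1-e^{L+A-B})\,dv=-\mu c_2t^{n+2b}(1+o(1))\,dv .$$
Also $t\partial_tv=(1-\mu)bt^b(1+o(1))$ at fixed $w$. A third application of the lemma, to $U+\mu V$, gives the identity and shows that $m\ne0$ if $c\neq0$. The function $W$ is the circle mean of $U+\mu V=w+o(1)$. All these means are real at real points, by symmetry under conjugation.
\end{proof}

In case (II) we compose the $f_i$ with these charts and rename $U,V,W$ as $u,v,w$. Then $v=\Psi(u)+t^b(1+o(1))$, where $\Psi(u)=V(U^{-1}(u))=u/(1-\mu)+o(1)$. We extend $\Psi$ to $\R$ by cutting off the $o(1)$. The curvature has only been divided by $U'V'$. In case (I) we keep the variables, and set $\Psi(u)=u$ and $\mu=0$. In both cases
$$|\Psi'|\approx1,\qquad|1+\mu\Psi'|\approx1 .$$

Now change the variable $t$ to $v$, separately for each sign of $t$. With $\delta_k=2^{-kb}$, we obtain the \emph{almost flat model}
\begin{equation}\label{af}
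\Lambda_k=\sum_\pm\iint f_0(u)f_1(v)f_2(\phi^\pm(u,v))\,\chi_k^\pm(u,v)\,du\,dv,
\end{equation}
$$\phi^\pm=u+\mu v+E^\pm(u,v),\qquad\chi_k^\pm=\frac1{\delta_k}\kappa_k^\pm\Big(u,\frac{v-\Psi(u)}{\delta_k}\Big).$$
The $\kappa_k^\pm$ are bounded in $C_c^\infty(\R^2)$, and $\int(\kappa_k^++\kappa_k^-)(u,z)\,dz=0$. We often omit the signs.

Either $E\equiv0$, or we introduce the following numbers:
$$\begin{array}{llll}
\text{case (I):}&\epsilon_k=|\nu|2^{-km},&\mu_k=\epsilon_k/\delta_k,&\sigma_k=\epsilon_k/\delta_k;\\[2pt]
\text{case (II):}&\epsilon_k=|\mu\nu|2^{-km},&\mu_k=|\mu|,&\sigma_k=\epsilon_k/(|\mu|\delta_k).
\end{array}$$
Since $m\notin\{0,b\}$, both $(\epsilon_k)$ and $(\sigma_k)$ are geometric progressions whose ratio is a nonzero integer power of $2$. Moreover $\sigma_k\le1$ for $0\le k\le k_1$, and $\epsilon_k/\delta_k\le\mu_k\lesssim1$. Within a small multiple of $\delta_k$ from $\supp\chi_k$, we have
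\begin{equation}\label{bounds}
\begin{gathered}
|\partial^\alpha E|\lesssim\epsilon_k\delta_k^{-|\alpha|},\qquad|E_u|\le\tfrac12,\qquad|\phi_v|\approx\mu_k,\\
\Big|\partial_u\partial_v\log\Big|\frac{\phi_v}{\phi_u}\Big|\Big|\approx\frac{\epsilon_k}{\mu_k\delta_k^3}.
\end{gathered}
\end{equation}
The first line follows from Cauchy's estimates. In case (II) the second line says that $|\K|\approx|\nu||t|^{m-3b}$, which we know. In case (I), $\phi_v/\phi_u$ is a constant times $t^{m-b}(1+o(1))$, and two differentiations give $\K=\frac{m-b}bt^{-2b}(1+o(1))$, as required.

\section{Proof of Theorem \ref{model}.}\label{models}

Let $\Lambda_k^\flat$ be the form \eqref{af} with $E$ replaced by $0$. Let $P_j$ be the Littlewood--Paley projection to frequencies $\approx2^j$, and let $\tP_j=\sum_{|i-j|\le C_1}P_i$, with $C_1$ large. The letter $c$ now denotes small positive constants.

\subsection{The basic estimates.}

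The images of the measure $|\chi_k|\,du\,dv$ under $u$, $v$ and $u+\mu v+\theta E$, $0\le\theta\le1$, have bounded densities. Indeed, each level curve meets $\supp\chi_k$ in a set of diameter $O(\delta_k)$, and $|E_u|\le\frac12$. So H\"older's inequality shows that $\Lambda_k$ and $\Lambda_k^\flat$ are uniformly bounded, and that
\begin{equation}\label{low}
|(\Lambda_k-\Lambda_k^\flat)(f_0,f_1,P_jf_2)|\lesssim2^j\epsilon_k\|f_0\|_{p_0}\|f_1\|_{p_1}\|P_jf_2\|_{p_2}.
\end{equation}
The next estimate starts exactly where \eqref{low} stops being useful. It is proved in Subsection \ref{smoothproof}.

\begin{prop}\label{smooth}
If $2^j\epsilon_k\ge1$, then
$$|\Lambda_k(f_0,f_1,P_jf_2)|\lesssim(2^j\epsilon_k)^{-c}\|f_0\|_{p_0}\|f_1\|_{p_1}\|P_jf_2\|_{p_2}.$$
\end{prop}

\begin{prop}\label{flat}
We have $\sum_k|\Lambda_k^\flat(f_0,f_1,f_2)|\lesssim\prod\|f_i\|_{p_i}$, uniformly in $\mu$.
\end{prop}

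\begin{proof}
For $x_1\in[0,1]$, substitute $u=x_0+\mu x_1$ and $v=x_2-x_1$, so that $u+\mu v=x_0+\mu x_2$. Then integrate in $x_1$. As $v$ is bounded on the supports, we obtain the form of Theorem \ref{tri}, with
\begin{gather*}
F_2=f_0(x_0+\mu x_1)\mathbf 1_{[0,1]}(x_1),\qquad F_0=f_1(x_2-x_1)\mathbf 1_{[0,1]}(x_1),\\
F_1=f_2(x_0+\mu x_2)\mathbf 1_{[-C,C]}(x_2),\qquad\varrho=x_2-x_1-\Psi(x_0+\mu x_1).
\end{gather*}
The three components of $\nabla\varrho=(-\Psi',-1-\mu\Psi',1)$ have size $\approx1$.
\end{proof}

\begin{lem}\label{nsp}
Let $\chi$ be smooth and supported in $[-C,C]$. Let $\varphi$ be smooth near its support, with $|\varphi|\le C$ and $|\varphi'|\approx1$. Suppose that $h$ has spectrum in $\{\lambda/2\le|\xi|\le2\lambda\}$, and that $\widehat g=0$ on $\{\lambda/C_0\le|\eta|\le C_0\lambda\}$, with $C_0$ large. Then
$$\Big|\int g\,(h\circ\varphi)\,\chi\Big|\lesssim(1+\lambda)^{-1}Mg(0)\,Mh(0),$$
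uniformly for $\chi,\varphi$ in bounded subsets of $C^\infty$.
\end{lem}

\begin{proof}
If $\lambda\lesssim1$, then $|h|\lesssim Mh(0)$ on $[-C,C]$, which suffices. Otherwise take a Schwartz function $\zeta$ with compact spectrum and $\zeta\ge1$ on $[-C,C]$. Replace $g,h,\chi$ by $\zeta g$, $\zeta h$ and $\chi/(\zeta\cdot\zeta\circ\varphi)$. The new functions satisfy $|\widehat g|\lesssim Mg(0)$ and $|\widehat h|\lesssim Mh(0)$, in terms of the old maximal functions. On their spectra, $\int\chi(z)e^{i\eta z+i\xi\varphi(z)}dz=O((\lambda+|\eta|)^{-3})$ by integration by parts. It remains to integrate in $\xi$ and $\eta$.
\end{proof}

Apply the lemma in $u$, at scale $\delta_k$, and then H\"older's inequality in $v$. For $\Lambda=\Lambda_k$ or $\Lambda_k^\flat$, we get
\begin{equation}\label{loc0}
|\Lambda(f_0-\tP_jf_0,f_1,P_jf_2)|\lesssim(2^j\delta_k)^{-1}\prod\|f_i\|_{p_i}.
\end{equation}
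Next apply it in $v$, with $\varphi(z)=(\phi(u,\Psi(u)+\delta_kz)-u-\mu\Psi(u))/(\mu_k\delta_k)$. Setting $j'=j+\lfloor\log_2\mu_k\rfloor$, we get
\begin{equation}\label{loc1}
\Big|\int(f_1-\tP_{j'}f_1)(v)\,P_jf_2(\phi)\,\chi_k\,dv\Big|\lesssim\frac{Mf_1(\Psi(u))\;MP_jf_2(u+\mu\Psi(u))}{1+2^j\mu_k\delta_k}.
\end{equation}
In case (II) this also holds with $u+\mu v$ in place of $\phi$.

\subsection{Summation over the scales.}\label{sum}

If $E\equiv0$, Proposition \ref{flat} proves Theorem \ref{model}. Otherwise normalize $\|f_i\|_{p_i}=1$, put $j_k=\lfloor\log_2(1/\epsilon_k)\rfloor$, and write $j=j_k+n$ throughout. Let $\Lambda_{k,n}=\Lambda_k$ for $n>0$, and $\Lambda_{k,n}=\Lambda_k-\Lambda_k^\flat$ for $n\le0$. Then
\begin{equation}\label{decomp}
\sum_k\Lambda_k=\sum_k\Lambda_k^\flat-\Sigma+\sum_{n\in\Z}R_n,
\end{equation}
where
$$\Sigma=\sum_k\sum_{n>0}\Lambda_k^\flat(f_0,f_1,P_jf_2),\qquad R_n=\sum_k\Lambda_{k,n}(f_0,f_1,P_jf_2).$$
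By Proposition \ref{flat}, it suffices to prove that $|\Sigma|\lesssim1$ and $|R_n|\lesssim2^{-c|n|}$.

Since $p_i\ge2$, we have $\sum_j\|\tP_jf_i\|_{p_i}^{p_i}\lesssim1$. By \eqref{low} and Proposition \ref{smooth},
$$|\Lambda_{k,n}(g_0,g_1,P_jf_2)|\lesssim2^{-c|n|}\|g_0\|_{p_0}\|g_1\|_{p_1}\|P_jf_2\|_{p_2}.$$
For fixed $n$, the map $k\mapsto j$ is injective. The map $k\mapsto j'$ takes each value $O(1)$ times, because $j'-j$ is constant in case (II) and $j'=kb+n+O(1)$ in case (I). So H\"older's inequality for sums gives
\begin{equation}\label{diag}
\sum_k|\Lambda_{k,n}(\tP_jf_0,\tP_{j'}f_1,P_jf_2)|\lesssim2^{-c|n|}.
\end{equation}

In each term of $\Sigma$ and $R_n$, replace $f_0$ by $\tP_jf_0$. By \eqref{loc0}, the error is $O(2^{-n}\sigma_k)$. As $(\sigma_k)$ is a nonconstant geometric progression bounded by $1$, the total error is $O(1)$ in $\Sigma$. In $R_n$ it is at most a multiple of
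$$\sum_k\min(2^{-c|n|},2^{-n}\sigma_k)\lesssim(1+|n|)2^{-c|n|}.$$

\medskip\noindent\textbf{Case (II).}
Here $(2^j\mu_k\delta_k)^{-1}\approx2^{-n}\sigma_k$. So \eqref{loc1} allows us to replace $f_1$ by $\tP_{j'}f_1$, with the same errors. Then \eqref{diag} bounds $R_n$. In $\Sigma$ we fix $j$ and sum in $k$ by Proposition \ref{flat}. This leaves
$$\sum_j\|\tP_jf_0\|_{p_0}\|\tP_{j'}f_1\|_{p_1}\|P_jf_2\|_{p_2}\lesssim1 .$$

\medskip\noindent\textbf{Case (I).}
Here $\Lambda_k^\flat=\int f_0\,f_2\,H_kf_1$, where $H_kf(u)=\int(\chi_k^++\chi_k^-)f(v)\,dv$. The operator
$$H_*f=\sup_{k'\le k''}\Big|\sum_{k=k'}^{k''}H_kf\Big|$$
is bounded on $L^{p_1}$. Indeed, a Fourier expansion of $\kappa_k^++\kappa_k^-$ in its first variable reduces it to maximal truncations of Calder\'on--Zygmund convolution operators. For fixed $j$, the set $\{k:j_k<j\}$ is an interval. So the main part of $\Sigma$ is at most
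$$\int H_*f_1\sum_j|\tP_jf_0|\,|P_jf_2|\lesssim1 .$$

For $n\le0$ we have $|P_jf_2(u+E)-P_jf_2(u)|\lesssim2^nMP_jf_2(u)$. For $n>0$ we use \eqref{diag} together with \eqref{loc1}, in which $2^j\mu_k\delta_k\approx2^n$. In both situations it remains to bound
$$2^{-|n|}\int Mf_1\sum_k|\tP_jf_0|\,MP_jf_2 .$$
This is $O(2^{-|n|})$, by the Cauchy--Schwarz, Fefferman--Stein and Littlewood--Paley inequalities. Theorem \ref{model} is thus reduced to Proposition \ref{smooth} and Theorem \ref{tri}.

\subsection{Proof of Proposition \ref{smooth}.}\label{smoothproof}

Dilate so that $\delta_k=1$. Write $\lambda$ for the new frequency, $\epsilon$ for the former $\epsilon_k/\delta_k$, and $L=\lambda\epsilon=2^j\epsilon_k$. We may assume that $L$ is large. Cut $\chi_k$ by a partition of unity into pieces $\chi$, each supported in the middle half of a square $Q=I\times I'$ of side $\approx1$ on which \eqref{bounds} holds. With $\omega=\phi_v/\phi_u$, we have on $Q$
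$$|\phi_u|\approx1,\quad|\omega|\approx\mu_k,\quad|\nabla^2\phi|\lesssim\epsilon\le\mu_k\lesssim1,\quad|\partial_u\partial_v\log|\omega||\gtrsim\epsilon/\mu_k .$$
Let $\Lambda_Q$ be the corresponding form.

\medskip\noindent\textbf{First step: linearization.}
Assume that $|f_i|\le1$ and that $f_2$ has spectrum in $\{|\xi|\approx\lambda\}$. Put $\ell=L^{-2/3}$, so that $\lambda\ell\gtrsim\lambda\ell\mu_k\ge L^{1/3}$. Let $\beta\in C_c^\infty$ have integral $1$, and put
$$g_u(x)=f_0(u+\ell x)\beta(x),\qquad h_v(y)=f_1(v+\ell y)\beta(y).$$
Average over the translations by $(\ell x,\ell y)$ and linearize $\phi$. Since $|f_2'|\lesssim\lambda$,
$$\Lambda_Q=\iint\chi(u,v)A(u,v)\,du\,dv+O(\ell+L\ell^2),$$
where, with $\phi$ and its derivatives evaluated at $(u,v)$,
$$A(u,v)=\iint g_u(x)h_v(y)f_2\big(\phi+\ell(\phi_ux+\phi_vy)\big)\,dx\,dy .$$

The variable $z=\phi_ux+\phi_vy$ is bounded, so we may multiply $f_2(\phi+\ell z)$ by a smooth cutoff in $z$. The product has $L^2$ norm $O(1)$, and its Fourier transform is $O((\lambda\ell+|\xi|)^{-2})$ outside a set $\{|\xi|\approx\lambda\ell\}$. Fourier inversion and the Cauchy--Schwarz inequality give
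$$|A(u,v)|^2\lesssim L^{-2/3}+\int_{|\xi|\approx\lambda\ell}|\widehat{g_u}(\xi)|^2\,|\widehat{h_v}(\omega\xi)|^2\,d\xi .$$
As $h_v$ has bounded support, $|\widehat{h_v}(\omega\xi)|^2\lesssim\int|\widehat{h_v}(\eta)|^2\jb{\eta-\omega\xi}^{-2}d\eta$.

Give $X=\{(u,\xi):u\in I,\ |\xi|\approx\lambda\ell\}$ the measure $|\widehat{g_u}(\xi)|^2d\xi\,du$, and give $Y=I'\times\R$ the measure $|\widehat{h_v}(\eta)|^2d\eta\,dv$. Their marginals in $u$ and $v$ have bounded densities. We have shown that
$$|\Lambda_Q|^2\lesssim L^{-1/3}+|Z|,\qquad Z=\{|\eta-\omega(u,v)\xi|\le L^{1/6}\}\subset X\times Y,$$
where $|Z|$ is the product measure.

\medskip\noindent\textbf{Second step: use of the curvature.}
By two applications of the Cauchy--Schwarz inequality, $|Z|^4$ is controlled by the measure of the set of $(u,\xi),(u',\xi')\in X$ and $(v,\eta),(v',\eta')\in Y$ for which all four pairs lie in $Z$. On $Z$ we have $|\omega\xi|\approx\lambda\ell\mu_k\gg L^{1/6}$, so
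$$\log|\omega(u,v)|=\log|\eta|-\log|\xi|+O\big(L^{1/6}/(\lambda\ell\mu_k)\big).$$
In the alternating sum of the four relations, the frequencies cancel. The mean value theorem then gives
$$\frac\epsilon{\mu_k}|u-u'|\,|v-v'|\lesssim\frac{L^{1/6}}{\lambda\ell\mu_k},\qquad\text{that is,}\qquad|u-u'|\,|v-v'|\lesssim L^{-1/6}.$$
Hence $|Z|^4\lesssim L^{-1/12}$, and $|\Lambda_Q|\lesssim L^{-1/96}$.

\medskip\noindent\textbf{Third step: interpolation.}
Let $I''$ be the $1$-neighbourhood of $\phi(Q)$, and consider the form $\Lambda_Q(f_0,f_1,\tP(h\mathbf 1_{I''}))$, where $\tP$ is the rescaled $\tP_j$. It has norm $O(L^{-1/96})$ on $L^\infty\times L^\infty\times L^\infty$. By H\"older's inequality in $u$, it has norm $O(1)$ on $L^{q_0}\times L^{q_1}\times L^{q_2}$ whenever $q_1\ge1$ and $1/q_0+1/q_2\le1$. This includes $q_i=(1-\theta)p_i$ for small $\theta>0$. So its norm on $\prod L^{p_i}$ is $O(L^{-c})$.

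Finally, let $h$ be the rescaled $P_jf_2$. Then $h=\tP(h\mathbf 1_{I''})+O(\lambda^{-1}\inf_{I''}Mh)$ on $\phi(Q)$, and $\lambda\gtrsim L$. Thus
$$|\Lambda_Q(f_0,f_1,h)|\lesssim L^{-c}\|f_0\|_{L^{p_0}(I)}\|f_1\|_{L^{p_1}(I')}\|Mh\|_{L^{p_2}(I'')}.$$
Each of the three families of intervals has bounded overlap, because $\Psi$ and $u+\mu\Psi(u)$ are bi-Lipschitz. Summing over $Q$ proves the proposition. \qed

\section{Proof of Theorem \ref{tri}.}\label{triangle}

Write $\Phi=F_0F_1F_2$. Each level surface of $\varrho$ is a Lipschitz graph over each coordinate plane. So H\"older's inequality gives, for all $s>0$,
\begin{equation}\label{single}
\int|\Phi|\,s^{-1}\jb{\varrho/s}^{-2}dx\lesssim\prod\|F_i\|_{p_i}.
\end{equation}
We may therefore assume that the sum in $k$ is finite, and that the $F_i$ are real, of norm $1$, compactly supported and constant on the squares of a grid.

Let $G_s$ be the centred Gaussian density on $\R^3$ with covariance $s^2\mathrm{Id}$. For $y\in\R^3$, put
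$$\Gamma(y,s)=s^3\partial_0\partial_1\partial_2(\Phi*G_s)(y),\qquad z=\varrho(y)/s,\qquad d\varpi=s^{-2}\,dy\,ds .$$

\begin{prop}\label{gauss}
We have $\int_{s\le1}|\Gamma|\,\jb z^{-10}d\varpi\lesssim1$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{tri}, assuming Proposition \ref{gauss}]
As $\kappa_k$ has mean zero, a Littlewood--Paley decomposition gives
\begin{equation}\label{LPk}
\kappa_k(x,z)=\sum_{l\in\Z}2^{-|l|}\,2^l\kappa_{k,l}(x,2^lz),
\end{equation}
where the $\kappa_{k,l}$ satisfy the same bounds and have spectrum in $\{\frac12\le|\xi|\le2\}$. Fix $l$. At most $|l|$ terms have $k+l<0$, and we bound them by \eqref{single}.

Each other kernel can be written as $s^{-1}\kappa(x,\varrho/s)$ for any $s\in[2^{-k-l-1},2^{-k-l}]$, where $\kappa$ has spectrum in $\{\frac14\le|\xi|\le2\}$. With $a=\nabla\varrho(x)$, define $\beta$ by
$$\widehat\beta(x,\xi)\,(-i\xi)^3a_0a_1a_2\,e^{-|a|^2\xi^2/2}=\widehat\kappa(x,\xi).$$
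Then $\beta$ and $\nabla_x\beta$ are bounded in $\mathcal S(\R)$. With $G'=\partial_0\partial_1\partial_2G_1$, we have $\int G'(h)\beta(x,z+a\cdot h)\,dh=\kappa(x,z)$. Taylor's formula gives
$$\int G'(h)\,\beta\Big(x+sh,\frac{\varrho(x+sh)}s\Big)dh=\kappa\Big(x,\frac{\varrho(x)}s\Big)+O\big(s\jb{\varrho(x)/s}^{-2}\big).$$
Multiply by $\Phi(x)/s$ and integrate. By \eqref{single},
$$\int\Phi\,s^{-1}\kappa(x,\varrho/s)\,dx=\int\Gamma(y,s)\,s^{-1}\beta(y,z)\,dy+O(s).$$
It remains to average in $ds/s$ and to sum over $k$ and $l$.
\end{proof}

\subsection{Matrix energies.}

The material of this subsection comes from \cite{OAI}. We include the short proofs. For a matrix $T\ge0$ and symmetric matrices $X,Y$ vanishing on $\ker T$, set
$$\HH_T(X,Y)=\frac3{2\pi}\int_0^\infty\tr\big[(T+r)^{-1}X(T+r)^{-1}Y\big]\sqrt r\,dr,$$
and $\HH_T(X)=\HH_T(X,X)$. In an eigenbasis of $T$, with eigenvalues $t_i$, we have $\HH_T(X)=\frac32\sum X_{ij}^2/(\sqrt{t_i}+\sqrt{t_j})$. So $\HH_T$ is the Hessian of $\tr T^{3/2}$ among matrices with a fixed kernel. The integral shows that $\HH_T(X)$ decreases when $T$ increases.

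If $S=ZZ^*$ and $B$ is symmetric, then
$$\HH_{Z^*Z}(Z^*BZ)=\frac3{2\pi}\int_0^\infty\tr\big[\big(S(S+r)^{-1}B\big)^2\big]\sqrt r\,dr=:\QQ_S(B).$$
This increases with $S$, since $S(S+r)^{-1}$ does.

\begin{lem}\label{trace}
Let $W=(W_{ij})_{0\le i,j\le2}$ be a real symmetric block matrix with $W_{ii}=0$. Let $S_i=\sum_jW_{ij}W_{ji}$, and let $B_0,B_1,B_2$ be symmetric. Then
$$|\tr(B_0W_{01}B_1W_{12}B_2W_{20})|\lesssim\max_i\|B_i\|\sum_i\QQ_{S_i}(B_i),$$
with an absolute constant.
\end{lem}

\begin{proof}
Let $B=\bigoplus B_i$. The trace equals $\frac16\tr(BW)^3$. Diagonalize $W$, with eigenvalues $|w_1|\ge|w_2|\ge\cdots$. Consider in $\sum w_iw_jw_kB_{ij}B_{jk}B_{ki}$ the triples whose least index is $m$, and sort them by the first position where $m$ occurs. They contribute
$$w_m\big(\langle Bx,x\rangle+\langle Bx,x'\rangle+\langle Bx',x'\rangle\big),$$
where $x=(w_kB_{km}\mathbf 1_{k\ge m})_k$ and $x'=(w_kB_{km}\mathbf 1_{k>m})_k$. Hence
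$$|\tr(BW)^3|\le3\|B\|\sum_{m\le k}|w_m|w_k^2B_{km}^2\lesssim\|B\|\,\QQ_{W^2}(B).$$
To conclude, note that $W^2\le3\bigoplus S_i$.
\end{proof}

Let $F_{ij}=F_{ji}^*$ be the finite matrix of values of the function which depends on $(x_i,x_j)$. Let $D_i$ be the diagonal matrix of the masses given to the grid intervals by the normal law with mean $y_i$ and standard deviation $s$. Let $\bar D_i$ be the same with standard deviation $2s$. For $\{h,i,j\}=\{0,1,2\}$, define
$$S_{hi}=D_h^{1/2}F_{hi}\bar D_iF_{ih}D_h^{1/2},\qquad e_{hi}=\tr S_{hi}^{3/2},\qquad e_h=\tr(S_{hi}+S_{hj})^{3/2}.$$

Each of these \emph{energies} $e$ equals $\tr(ZZ^*)^{3/2}=\tr(Z^*Z)^{3/2}$ for a matrix $Z$ of constant rank, so it is smooth in $(y,s)$. When only the weight with index $l$ varies, one of the two Gram matrices, say $T$, is affine in this weight and has a fixed kernel. Put $H_l[e]=\HH_T(s\partial_lT)\ge0$. The heat equation for the weights and the chain rule give
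\begin{equation}\label{heat}
\sum_l\tau_l^2H_l[e]=\sum_l\tau_l^2s^2\partial_l^2e-s\partial_se,\qquad\tau_h=1,\quad\tau_i=\tau_j=2 .
\end{equation}

The matrix $S=S_{hi}+S_{hj}$ satisfies $\partial_i\partial_jS=0$, and it dominates each summand. Therefore
\begin{equation}\label{mixed}
|s^2\partial_i\partial_je_h|=|\HH_S(s\partial_iS_{hi},s\partial_jS_{hj})|\le H_i[e_{hi}]+H_j[e_{hj}].
\end{equation}
We also have
\begin{equation}\label{cubic}
|\Gamma|\lesssim\sum_hH_h[e_h].
\end{equation}
To see this, take $W_{ij}=\bar D_i^{1/2}F_{ij}\bar D_j^{1/2}$ and $B_i=(s\partial_iD_i)\bar D_i^{-1}$ in Lemma \ref{trace}. The trace there is $\Gamma$, and $\|B_i\|\lesssim1$. Let $Z_0=[F_{hi}\bar D_i^{1/2}\ \ F_{hj}\bar D_j^{1/2}]$ and $T(D)=Z_0^*DZ_0$. Since $\bar D_h\ge\frac12D_h$,
$$\QQ_{S_h}(B_h)=\HH_{T(\bar D_h)}\big(T(s\partial_hD_h)\big)\lesssim\HH_{T(D_h)}\big(T(s\partial_hD_h)\big)=H_h[e_h].$$

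\subsection{Proof of Proposition \ref{gauss}.}

\noindent\textbf{First step: stopping regions.}
For $y'=(y_0,y_1)$, take the point of $\{\varrho=0\}$ above $y'$, and let $m_i(y')$ be the value there of the planar maximal function $M_2F_i$. Then $\|m_i\|_{p_i}\lesssim1$. So the bounded open sets $O_n=\{\max_im_i^{p_i}>2^n\}$ satisfy $\sum_{n\in\Z}2^n|O_n|\lesssim1$.

Let $d_n(y')=\operatorname{dist}(y',O_n^c)$. The regions $d_{n+1}<s\le d_n$ cover all $(y,s)$. Fix $n$ and divide each $F_i$ by $2^{n/p_i}$, which divides $\Gamma$ by $2^n$. Put $d=\min(d_n,1)$ and $d'=\max(d_{n+1},s_0)$, where $s_0>0$. It suffices to prove, uniformly in $s_0$, that
\begin{equation}\label{tent}
\int_{d'\le s\le d}|\Gamma|\,\jb z^{-10}d\varpi\lesssim|O_n| .
\end{equation}

There is a smooth compactly supported $\omega(y',s)\ge0$, equal to $1$ on $\{d'\le s\le d\}$ and supported in $\{d'\lesssim s\lesssim d\}$, whose derivatives of order $k\ge1$ are $O(s^{-k})$ and vanish unless $s\approx d$ or $s\approx d'$. For instance, let $d_s,d_s'$ be mollifications of the $1$-Lipschitz functions $d,d'$ at scale $s/10$. Take $\omega=\theta(d'_s/s)(1-\theta(4d_s/s))$, where $\theta$ decreases from $1$ to $0$ on $[2,3]$.

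On $\supp\omega$ we have $y'\in O_n$ and $s\lesssim1$. Moreover, $y$ lies within $O(s\jb z)$ of a point of $\{\varrho=0\}$ at which the three renormalized maximal functions are $O(1)$. Now $\tr S_{hi}$ is a Gaussian average at scale $s$ of the square of one of the functions, so it is $O(\jb z^2)$. Hence every energy satisfies
\begin{equation}\label{ebound}
e\lesssim\jb z^3\qquad\text{on }\supp\omega .
\end{equation}

\medskip\noindent\textbf{Second step: a localized energy inequality.}
We claim that, for every energy $e$, all $i\ne j$ and $A\in\{8,10\}$,
\begin{equation}\label{ibp}
\sum_l\int H_l[e]\,\omega\jb z^{-A}d\varpi\lesssim\int|s^2\partial_i\partial_je|\,\omega\jb z^{2-A}d\varpi+|O_n| .
\end{equation}
Put $\zeta=\jb z^{-A}$ and $\zeta_1=\jb z^{2-A}/(A-2)$, so that $\zeta_1''=-(z\zeta)'$. With $a_l=\partial_l\varrho(y)$ and $\alpha=\sum\tau_l^2a_l^2$, define
$$\Omega=\frac{\omega\,\zeta(z)}s,\qquad\widetilde\Omega=\frac{\omega\,(\zeta_1(z)+\alpha\zeta(z))}{s\,a_ia_j}.$$
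Compare $(s\partial_s+\sum\tau_l^2s^2\partial_l^2)\Omega$ with $s^2\partial_i\partial_j\widetilde\Omega$. In each of them, the terms in which no derivative falls on $\omega$ or on the $a_l$ add up to $s^{-1}\omega(\zeta_1''+\alpha\zeta'')$. So their difference $\mathcal E$ is supported in $\supp\omega$ and satisfies
$$|\mathcal E|\lesssim s^{-1}\jb z^{2-A}\big(s+\mathbf 1_{s\approx d}+\mathbf 1_{s\approx d'}\big).$$

Integrate \eqref{heat} against $\Omega\,dy\,ds/s$ and integrate by parts:
$$\sum_l\tau_l^2\int H_l[e]\,\Omega\,dy\frac{ds}s=\int s^2\partial_i\partial_je\;\widetilde\Omega\,dy\frac{ds}s+\int e\,\mathcal E\,dy\frac{ds}s .$$
There are no boundary terms. Indeed, $(y',s)$ stays in a compact set, and the logarithmic derivatives of the weights in $y$ grow at most linearly, so the derivatives of $e$ which occur are $O(\jb{y_2}^2)$. In the last integral we use \eqref{ebound} and integrate first in $y_2$, then in $s$, and then in $y'\in O_n$. The result is $O(|O_n|)$, which proves \eqref{ibp}.

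\medskip\noindent\textbf{Third step: conclusion.}
The energy $e_{hi}$ does not depend on $y_j$. So \eqref{ibp} with $A=8$ gives
$$\int H_i[e_{hi}]\,\omega\jb z^{-8}d\varpi\lesssim|O_n| .$$
By \eqref{mixed}, and by \eqref{ibp} with $A=10$, it follows that $\int H_h[e_h]\,\omega\jb z^{-10}d\varpi\lesssim|O_n|$. Now \eqref{cubic} gives \eqref{tent}. This completes the proofs of Theorems \ref{tri} and \ref{main}. \qed

\section{More general exponents: proof of Theorem \ref{trans}.}\label{more}

Taking $\gamma_1$ or $\gamma_2$ as the new variable $x$ shows that the adjoints of a sum of dyadic pieces are of the same nondegenerate type, up to relative errors $O(2^{-k})$ at scale $2^{-k}$. By interpolation between adjoints \cite[Section 3]{MTT}, it suffices to treat the open triangle
\begin{equation}\label{triang}
1<p,q<2,\qquad r>2/3 .
\end{equation}
Note that $r<1$ there.

\subsection{Reduction to the flat part.}

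For small $a$, the map $(x,t)\mapsto(\gamma_1,\gamma_2)$ is a diffeomorphism onto its image. Let $|T|_k$ be the dyadic piece at scale $2^{-k}$, with absolute values inside the integral. If $|I|=2^{-k}$, then
\begin{equation}\label{L1}
\frac1{|I|}\int_I|T|_k(f,g)\lesssim\inf_IMf\,\inf_IMg .
\end{equation}
In particular, single scales are uniformly bounded in the range \eqref{triang}. We also use \cite[Lemma 2.1]{GK}: for $r\le1$ and functions $h_I\ge0$ supported in intervals $I$,
\begin{equation}\label{GK}
\Big\|\sum_Ih_I\Big\|_r\lesssim\Big\|\sum_I\Big(\frac1{|I|}\int h_I\Big)\mathbf 1_I\Big\|_r .
\end{equation}

We now follow Section \ref{reduction}. By \eqref{L1}, the pieces with $2^{-k}\gtrsim|\rho|$ contribute to $\|T(f,g)\|_r^r$ at most a multiple of
$$\sum_k2^{-k}\inf_{|x|\le2^{-k}}(Mf\,Mg)^r\lesssim\int(Mf\,Mg)^r .$$
They include all the large displacements. For the remaining exceptional pieces, the intervals $I$ have bounded overlap, so \eqref{L1} suffices. All the other pieces give models of type (II), with $b=1$ and a fixed $\mu\ne0,1$. No relabelling is needed, and the models are again summed by H\"older's inequality.

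Regard the terms $R_n$ of \eqref{decomp} as bilinear operators, and replace $f_1$ by $\tP_{j'}f_1$ in each summand. By \eqref{loc1}, the error has norm at most a multiple of $\sum_k\min(1,2^{-n}\sigma_k)\lesssim1+|n|$. The rest has norm $O(1)$, by \eqref{L1} in the straightened variables, \eqref{GK}, and the Cauchy--Schwarz, Fefferman--Stein and Littlewood--Paley inequalities. Interpolating with the bound $2^{-c|n|}$ of Subsection \ref{sum}, we obtain exponential decay in $|n|$ throughout \eqref{triang}.

It remains to treat
$$\sum_k\Lambda_k^\flat(f_0,f_1,P_{\le j_k}f_2),\qquad2^{j_k}\gtrsim2^k .$$
The projection is absent if $E\equiv0$.

\subsection{The flat part.}

Rescale $v$ so that the argument of $f_2$ is $u+v$. Then $\Psi'=\alpha+o(1)$, with $\alpha=\mu/(1-\mu)\notin\{0,-1\}$. Fix a small dyadic number $\varepsilon$ depending on $\alpha$, and take $N$ so large that $|\Psi'-\alpha|\le\varepsilon$.

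Use \eqref{LPk}, fix $l$, and discard as before the terms with $s=2^{-k-l}>1$. The multiplier of $P_{\le j_k}$ is smooth at scale $1/s$, up to powers of $2^l$ when $l>0$. These losses are harmless, because $\kappa_{k,l}$ decreases faster than any power of $2^{-l}$ as $l\to+\infty$. After a finite splitting, the kernels are $s^{-1}\kappa_s(u,(v-\Psi(u))/s)$, with spectrum in $[\xi_*-\varepsilon,\xi_*+\varepsilon]$ and $|\xi_*|\approx1$.

Let $\theta$ be a Schwartz function with spectrum in $[-1,1]$ whose integer translates add up to $1$. For a dyadic interval $I$ with length $s/\varepsilon$ and centre $c_I$, put
$$\chi_I(u,v)=\theta\Big(\frac{u-c_I}{|I|}\Big)\,\frac1s\,\kappa_s\Big(c_I,\frac{v-\Psi(c_I)-\Psi'(c_I)(u-c_I)}s\Big).$$
The kernel differs from $\sum_I\chi_I$ by $O(\jb{(v-\Psi(u))/s}^{-4})$. This is $s$ times a single-scale kernel, so these errors are summable. The form with kernel $\chi_I$ is a multiple of
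$$\iiint\widehat{f_0}(\xi_0)\,\widehat{f_1}(\xi_1)\,\widehat{P_{\le j_k}f_2}(-\xi_2)\,\widehat{\chi_I}(\xi_2-\xi_0,\xi_2-\xi_1)\,d\xi,$$
where
$$\widehat{\chi_I}(\eta,\eta')=|I|\,e^{-i\eta c_I-i\eta'\Psi(c_I)}\,\widehat\theta\big(|I|(\eta+\Psi'(c_I)\eta')\big)\,\widehat{\kappa_s}(c_I,s\eta').$$

Cut $\xi_2$ smoothly into intervals of length $\approx1/|I|$, remove the phase, and expand in a Fourier series in $(\xi_0,\xi_1,\xi_2)$. After replacing $f_2$ by its conjugate, we are left with a rapidly convergent series of model sums
\begin{equation}\label{modelsum}
\sum_P|I_P|^{-1/2}\prod_{i=0}^2|\langle f_i,\varphi_{P,i}\rangle|,\qquad P=(I_P,\xi_P),\quad\xi_P\in|I_P|^{-1}\Z .
\end{equation}
Here $\varphi_{P,i}$ is an $L^2$-normalized wave packet. Its spectrum lies in an interval $\omega_{P,i}$ with length $C/|I_P|$ and centre $\xi_P+\beta_i/(\varepsilon|I_P|)$, where $\beta=(\alpha\xi_*,-\xi_*,0)$ and $C$ does not depend on $\varepsilon$. The $\beta_i$ are distinct, so for small $\varepsilon$ these are the usual tri-tiles of the bilinear Hilbert transform. The only difference is that $\varphi_{P,i}$ is centred at $\Psi_i(c_{I_P})$, where
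$$\Psi_0(u)=u,\qquad\Psi_1(u)=\Psi(u),\qquad\Psi_2(u)=u+\Psi(u).$$

We recall the standard tools, for finite sparse families of tri-tiles (see \cite{MTT}). A $j$-tree $\mathbf T$ with top $P_0$ is a set of tri-tiles $P$ with $I_P\subset I_{\mathbf T}:=I_{P_0}$ and $\omega_{P_0,j}\subset3\omega_{P,j}$. The quantity $\size_i(\mathbf Q)$ is the supremum of $(|I_{\mathbf T}|^{-1}\sum_{P\in\mathbf T}|\langle f_i,\varphi_{P,i}\rangle|^2)^{1/2}$ over the $j$-trees $\mathbf T\subset\mathbf Q$ with $j\ne i$. When $\Psi_i$ is the identity, the following hold.
\begin{itemize}
\item[(a)] A tree $\mathbf T$ contributes at most $|I_{\mathbf T}|\prod_i\size_i(\mathbf T)$ to \eqref{modelsum}.
\item[(b)] If $\size_i(\mathbf Q)\le\sigma$, one can remove trees with $\sum|I_{\mathbf T}|\lesssim\sigma^{-2}\|f_i\|_2^2$ so that the rest has $\size_i\le\sigma/2$.
\item[(c)] For every $A$, $\size_i(\mathbf Q)\lesssim\sup_{P\in\mathbf Q}|I_P|^{-1}\int|f_i(x)|\,\jb{(x-c_{I_P})/|I_P|}^{-A}dx$.
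\end{itemize}

Statement (a) is the Cauchy--Schwarz inequality, so it holds in our setting. For the other two, move each $I_P$ to the dyadic interval of the same length which contains $\Psi_i(c_{I_P})$, and keep the frequencies. After a finite splitting this map is injective, and $\varphi_{P,i}$ is an ordinary wave packet for the moved tri-tile. Since $\Psi_i$ is bi-Lipschitz, the map and its inverse send each $j$-tree into $O(1)$ $j$-trees whose tops have the same length and the same frequencies. So the sizes before and after the move are comparable. Hence (b) remains true, after $O(1)$ iterations, and (c) remains true with $f_i\circ\Psi_i$ in place of $f_i$.

Iterating (b) and using (a), we find that a family $\mathbf Q$ contributes at most a multiple of
$$\prod_i\size_i(\mathbf Q)^{\theta_i}\|f_i\|_2^{1-\theta_i},\qquad\theta_i>0,\quad\sum\theta_i=1 .$$
Let $|f_i|\le\mathbf 1_{E_i}$, and assume that $f_0$ vanishes on
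$$O=\bigcup_{i=1,2}\{M(\mathbf 1_{E_i}\circ\Psi_i)>C|E_i|/|E_0|\}.$$
For large $C$ we have $|O|\le|E_0|/2$. On the tri-tiles with $1+\operatorname{dist}(I_P,O^c)/|I_P|\approx2^d$, statement (c) gives $\size_i\lesssim2^d|E_i|/|E_0|$ for $i=1,2$, and $\size_0\lesssim2^{-Ad}$. Summing over $d\ge0$, we bound \eqref{modelsum} by a multiple of
$$|E_1|^{(1+\theta_1)/2}\,|E_2|^{(1+\theta_2)/2}\,|E_0|^{-(\theta_1+\theta_2)/2}.$$
This is the restricted weak type estimate at every point of \eqref{triang}. Interpolation gives the strong type, and Theorem \ref{trans} is proved. \qed

\section{Continuities for symbols with a variable singular line.}\label{last}

\begin{proof}[Proof of Corollary \ref{pdo}]
Define $K$ by $\widehat K=\tau$. Up to a constant,
$$T_\sigma(f,g)(x)=\int f(x-\lambda_1(x)t)\,g(x-\lambda_2(x)t)\,K(x,t)\,dt .$$
The kernel satisfies \eqref{kernel} and decreases rapidly as $|t|\to\infty$. After smooth cutoffs, Theorem \ref{main} bounds the part where $x\in I$ and $t$ is small by $\|f\|_{L^p(2I)}\|g\|_{L^q(2I)}$. For almost every $x\in I$ and every $A$, the part where $|t|\approx2^k\gtrsim1$ is at most a multiple of
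$$2^{-Ak}M_2(f\mathbf 1_{C2^kI})(x)\,M_2(g\mathbf 1_{C2^kI})(x).$$
This proves the local estimate.

In the periodic case, the constant is the same for all translates of a period interval by multiples of the period. We sum over these translates by H\"older's inequality. The term of index $k$ loses a factor $2^{k/r}$, so it suffices to take $\delta=1$.
\end{proof}

\begin{rem}
As in the linear theory, Theorems \ref{main} and \ref{trans} fail for $C^\infty$ maps. Take $\gamma_1=x-t$, $\gamma_2=x+t+h(t)$ and $K=\psi(x)\psi(t)\,\mathrm{p.v.}\frac1t$, where $\psi\ge0$ is an even cutoff equal to $1$ near $0$. Choose a smooth $h$ which vanishes for $t\le0$ and equals a constant $h_n>0$ on $[t_n,nt_n]$, with $t_n$ and $h_n$ tending rapidly to $0$. Let $f(y)=g(y)=e^{i\pi y/h_n}$ on a fixed large interval. For $x$ near $0$,
$$|T(f,g)(x)|\ge\int_0^\infty\big(1-\cos(\pi h(t)/h_n)\big)\psi(t)\frac{dt}t\ge2\log n .$$
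\end{rem}

\begin{rem}
For degenerate maps we have obtained only the range \eqref{L2range}. We do not know whether Theorem \ref{main} holds for all $1<p,q,r<\infty$, nor whether it extends to $x\in\R^d$.
\end{rem}

\end{document}
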